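\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newcommand{\on}{\operatorname}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\FX}{\mathfrak{X}}
\newcommand{\FM}{\mathfrak{M}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\ev}{\on{ev}}
\newcommand{\Gr}{\on{Gr}}

\begin{document}
\title{Arc schemes and quantum cohomology of complete intersection quotients.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

One expects the quantum cohomology $HQ(X)$ of a projective manifold to be a semi-infinite cohomology of its loop space. For a toric Fano variety, Arkhipov and Kapranov \cite{AK} turned this into a theorem about formal arcs. They showed that $HQ(X)$ is the cohomology ring of a scheme $\Lambda^0X$, localized with respect to the Gysin maps of its self-embeddings. Outside the toric case $\Lambda^0X$ is in general singular, and they did not expect its ring structure to be directly related to $HQ(X)$.

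In this paper we extend their theorem to smooth quotients $X=Y/\!/G$, where $Y$ is a conical complete intersection and $G$ is a connected reductive group. We replace cohomology by the stable Borel--Moore homology of the jet schemes of $Y$, and we multiply classes by letting two jets collide. For toric $X$ this gives back the ring of \cite{AK}. Our main result is Theorem \ref{main}. It implies that
$$\sH^\bullet(\Lambda^0X)\otimes_{\CC[A_+]}\CC[A]\simeq HQ(X)$$
as algebras, for every Fano manifold whose Cox ring is a complete intersection. The right-hand side is the whole quantum cohomology, with its primitive and odd classes. The theorem also covers non-Fano $X$, after a completion and a shift by the mirror map, and non-abelian $G$, for which the self-embeddings become Hecke correspondences.

For example, let $Y\subset\CC^N$ be the cone over a smooth hypersurface of degree $d<N$. The first $d$ equations of the arc scheme of $Y$ vanish identically on the arcs through the vertex. So multiplication by $t$ has virtual codimension $N-d$, which is the Fano index. The excess intersection formula then gives the known relation $h^{N-1}=d^dq\,h^{d-1}$; see \ref{example}.

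The closest earlier results are those of Iritani \cite{Ir1,Ir2}, which develop the approach of Givental \cite{Gi} and Vlassopoulos \cite{Vl}. They recover quantum $D$-modules of toric complete intersections from polynomial loops in the ambient toric variety, and they concern the classes restricted from that variety. For non-Fano toric varieties see also \cite{GW}. Our Hecke relations are modeled on the formula of Pomerleano and Teleman \cite{PT} for reductions of compact monotone manifolds, and on the convolution diagrams of \cite{BFN}; compare \cite{BT}. The product comes from the factorization structure of \cite{KV}. Budur \cite{Bu} has constructed such a fusion product for loops in a smooth affine variety, and lists a counterpart for small quantum cohomology as a next step. Our comparison map follows the construction of quantum tautological classes \cite{PSZ,CK,Lee}. The new point there is that any Borel--Moore class on the singular jet schemes can be inserted into quasimap invariants.

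One would like the displayed isomorphism for all Fano manifolds, with no condition on the Cox ring. We show in \ref{general} that the direct extension of our construction to that generality gives the wrong answer. We do not know whether another model of the arc scheme works for every $X$.

\section{Quantum cohomology of GIT quotients (after Ciocan-Fontanine, Kim, Maulik and Zhou).}

\subsection{The quotient presentation.}\label{setup}
All (co)homology has complex coefficients, and the Koszul sign rule is understood. We fix the following data.
\begin{itemize}
\item[(1)] A connected reductive group $G$, representations $V\ne0$ and $W$, and an equivariant polynomial map $f:V\to W$. We assume that $Y=f^{-1}(0)$ is reduced and irreducible, of codimension $\dim W$.
\item[(2)] A central cocharacter $\delta$ of $G$ with positive weights on $V$.
\item[(3)] A character $\theta$ whose stable and semistable loci in $Y$ coincide. We assume that this locus $Y^s$ is nonempty and smooth, with a free action of $G$.
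\end{itemize}
Then $X=Y^s/G$ is a smooth projective variety, open in the stack $\FX=[Y/G]$. Replacing $\theta$ by a multiple, we choose polynomials $\sigma_i$ on $V$ with $\sigma_i(gv)=\theta(g)\sigma_i(v)$ whose common zero locus in $Y$ is $\mathcal D=Y-Y^s$.

Let $A$ be the lattice dual to the character lattice of $G$. We regard characters as linear functions on $A$ and put $c_1=\det V-\det W$. There is a natural map $H_2(X,\BZ)\to A$. We call the presentation {\em Fano} if $\theta=\rho c_1$ with $\rho>0$.

Examples are smooth projective toric varieties, smooth connected hypersurfaces in them, complete intersections in projective spaces and flag varieties of type A. A Fano manifold whose Cox ring is a complete intersection has a Fano presentation, with $Y$ the spectrum of that ring and $G=\on{Hom}(\on{Pic}X,\CC^*)$; see \cite{ADHL}.

We grade $\CC[A]$ by $\deg q^a=2c_1(a)$. Let $\CN_{\ge k}$ be the closed span of the $q^a$ with $\theta(a)\ge k$ in the completion $\CN$ of $\CC[A]$ with respect to these spans. Completions are always taken in each degree separately. For $\tau\in H^{ev}(X)\otimes\CN_{\ge1}$ of degree $2$, we write $HQ_\tau(X)$ for $H^\bullet(X)\otimes\CN$ with the big quantum product $*_\tau$. The small quantum cohomology is $HQ(X)=HQ_0(X)$. In the Fano case $\CN=\CC[A]$.

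\subsection{Quasimaps.}
Consider a nodal curve $C$ of genus $0$ with distinct smooth markings $x_1,\dots,x_k$. Nodes and markings are called special points. Let $y_1,\dots,y_l$ be further, {\em light} points, which are non-special but may coincide. A quasimap is a morphism $u:C\to\FX$ such that $u^{-1}(\FX-X)$ is finite and contains no special point. Its class $\beta\in A$ records the degrees of the line bundles associated to characters.

A quasimap is stable if each component has at least two special points, and each component with exactly two has positive $\theta$-degree or carries a light point. Stable quasimaps form a proper Deligne--Mumford stack $Q_{k|l}(\beta)$, with evaluation maps $\ev_i$ to $X$ at the $x_i$ and a virtual class \cite{CKM,CK}. Only finitely many classes occur with $\theta(\beta)$ below a given bound, and $\theta(\beta)>0$ unless $u$ is constant. Using the Poincar\'e pairing, define a product $\circ$ by
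$$(\alpha_1\circ\alpha_2,\alpha_3)=\sum_\beta q^\beta\int_{[Q_{3|0}(\beta)]^{vir}}\prod_{i}\ev_i^*\alpha_i .$$

\begin{prop}\label{wall}
There are a class $\tau\in H^{ev}(X)\otimes\CN_{\ge1}$ of degree $2$, and a class $\upsilon\equiv1$ modulo $\CN_{\ge1}$ of degree $0$, such that $\alpha_1\circ\alpha_2=\upsilon*_\tau\alpha_1*_\tau\alpha_2$. In the Fano case $*_\tau$ is the small quantum product.
\end{prop}

\begin{proof}
Let $F(\mathbf t)$ be the genus $0$ descendant Gromov--Witten potential of $X$. Zhou's wall-crossing theorem \cite[Corollary 1.11.3]{Zh} says that the quasimap potential equals $F(\mathbf t+\mu(-z))$, up to terms constant and linear in $\mathbf t$. Here $\mu(z)\in H^{ev}(X)[z]\widehat\otimes\CN_{\ge1}$ is the part of $zI(q,z)-z$ polynomial in $z$, where $I$ is the small $I$-function. It has degree $2$ for $\deg z=2$. Thus $\circ$ is given by the third derivatives of $F$ at $\mathbf t=\mu(-z)$.

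Define $\tau(\mathbf t)$ by $(\tau(\mathbf t),\alpha)=\partial_1\partial_\alpha F(\mathbf t)$. The constitutive relation \cite{DW} states that $(\partial_\alpha\partial_{\alpha'}F)(\mathbf t)=(\partial_\alpha\partial_{\alpha'}F)(\tau(\mathbf t))$. Differentiating it gives
$$\partial_{\alpha_1}\partial_{\alpha_2}\partial_{\alpha_3}F=(\alpha_1*_\tau\alpha_2,\partial_{\alpha_3}\tau).$$
The left side is symmetric, so $\partial_\alpha\tau=\alpha*_\tau\partial_1\tau$. We take for $\tau$ and $\upsilon$ the values of $\tau(\mathbf t)$ and $\partial_1\tau(\mathbf t)$ at $\mu(-z)$. In the Fano case the degree forces $\tau$ to be a multiple of $1\in H^0(X)$, and such a shift does not change the product.
\end{proof}

\section{Homology of the arc scheme.}

\subsection{Gysin maps.}
From now on $H_\bullet(B)$ denotes the Borel--Moore homology of a stack $B$. Zero loci, mapping stacks and fiber products are taken in the derived sense. This does not affect homology and serves only to define Gysin maps.

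A morphism $\pi:B'\to B$ is quasi-smooth if its tangent complex is perfect and lies in degrees $\le1$. If $d$ is its virtual relative dimension, there is a Gysin map $\pi^!:H_i(B)\to H_{i+2d}(B')$ with the following properties \cite{Kh}.
\begin{itemize}
\item[(i)] It is compatible with composition, and commutes with proper direct images in Cartesian squares (base change).
\item[(ii)] It is induced by a morphism of dualizing complexes $\pi^*\omega_B[2d]\to\omega_{B'}$. Hence it respects supports and commutes with boundary maps.
\item[(iii)] For $B$ a point, it gives the virtual class of $B'$.
\end{itemize}
It is an isomorphism if $\pi$ is an affine bundle or a gerbe under a unipotent group. For quasi-smooth $B$ we put $\sH^d(B)=H_{2\on{vdim}B-d}(B)$, so that Gysin maps preserve degrees.

\begin{lem}\label{pure}
Let $U$ be open in a quotient stack $B$ of finite type. If $H_i(U)$ is pure of weight $-i$, then $H_i(B)\to H_i(U)$ is surjective.
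\end{lem}

\begin{proof}
The weights of $H_{i-1}(B-U)$ are at least $1-i$ \cite{De}, as one sees on a finite-dimensional approximation of the Borel construction. So the boundary map vanishes.
\end{proof}

\subsection{Jets and the fusion product.}
For an effective divisor $D$ on a smooth curve put $J_D=\on{Map}(D,\FX)$. This is the quotient by $\on{Map}(D,G)$ of the zero locus of $f:V\otimes\CO_D\to W\otimes\CO_D$. Write $J_n$ for $J_{n[0]}$, where $0\in\mathbb A^1=\on{Spec}\CC[t]$, and $J_nY$ for the scheme of points of $Y$ modulo $t^n$. Then
$$\sH^d(J_n)=H^G_{2n\dim Y-d}(J_nY).$$
For $D'\ge D$ the restriction $J_{D'}\to J_D$ is quasi-smooth, since it adds new variables and imposes new equations. Using its Gysin maps we define
$$R=\varinjlim_n\sH^\bullet(J_n).$$

The stacks $J_{m[0]+n[s]}$ form a family over the $s$-line. Its fiber at $0$ is $J_{m+n}$. Over $s\ne0$ the coordinates $t$ and $t-s$ identify it with the constant family $J_m\times J_n$. For $\xi\in\sH^\bullet(J_m)$ and $\eta\in\sH^\bullet(J_n)$, define the {\em fusion product}
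$$\xi\cdot\eta\in\sH^\bullet(J_{m+n})$$
to be the specialization of $\xi\boxtimes\eta$. In other words, it is the boundary at $s=0$ of the class $\xi\boxtimes\eta\boxtimes[(0,\infty)]$ carried by the part of the family over the positive real ray.

Put $\CO=\CC[[t]]$, $V_\CO=V\otimes\CO$ and $W_\CO=W\otimes\CO$. For $\gamma\in V_\CO$ let $\ell(\gamma)=\min_i\on{ord}_t\sigma_i(\gamma)$. For $n>k$, the conditions $\ell\ge k$ and $\ell=k$ define a closed substack $J_n^{\ge k}$ and a locally closed substack $J^{=k}_n$ of $J_n$. Let $F^kR$ consist of the classes supported on $J_n^{\ge k}$ for some $n$, and put $F^\infty R=\bigcap_k F^kR$.

\begin{prop}\label{ring}
The fusion product makes $R$ an associative, graded commutative, unital ring, and $F^kR\cdot F^lR\subset F^{k+l}R$. Restriction to $J_n^{=0}$ gives a surjection $\kappa:R\to H^\bullet(X)$ with kernel $F^1R$.
\end{prop}

\begin{proof}
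The Gysin maps for the families $J_{m'[0]+n'[s]}\to J_{m[0]+n[s]}$ commute with specialization, so the product is defined on $R$. The class of the point $J_0$ is a unit.

The composite of two boundary maps is zero. Apply this to the class of $\xi\boxtimes\eta$ over the upper half-plane. We find that specialization along the negative ray gives the same product. Translation by $-s$ then exchanges the two factors, which proves commutativity.

For associativity use the family $J_{l[0]+m[s_1]+n[s_2]}$ over the real sector $0\le s_1\le s_2$. The class $\xi\boxtimes\eta\boxtimes\zeta$ over the open sector has boundaries $(\xi\cdot\eta)\boxtimes\zeta$ and $\xi\boxtimes(\eta\cdot\zeta)$ on the two open edges, with opposite orientations. Their boundaries at the vertex must cancel.

If $\xi$ and $\eta$ are supported on $J_m^{\ge k}$ and $J_n^{\ge l}$, then $\xi\boxtimes\eta$ lives on the closed subfamily where all $\sigma_i$ vanish along $k[0]+l[s]$. Its special fiber is $J_{m+n}^{\ge k+l}$.

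Finally, $J_n^{=0}$ is the jet scheme of $X$, an affine bundle over $X$. So the last assertion follows from Lemma \ref{pure}.
\end{proof}

As in \cite{AK}, put $\Lambda^0X=(L^0Y-L^0\mathcal D)/G$, where $L^0$ denotes the scheme of formal arcs. It is the union of the open sets $\{\ell<k\}$, and $F^\infty R$ consists of the classes which vanish on all of them.

\begin{defn}
The homology ring of the arc scheme is $\sH^\bullet(\Lambda^0X)=R/F^\infty R$.
\end{defn}

\noindent{\bf Remark:} If $Y=V$, all our families are smooth, and $R=H^\bullet_G(pt)$ with the cup product. The codimension of $J_n^{\ge k}$ tends to infinity with $k$, so $F^\infty R=0$. For toric $X$ we thus recover the ring $H^\bullet(\Lambda^0X)=\on{Sym}H^2(X)$ of \cite{AK}.

\section{Self-embeddings and Hecke correspondences.}

Let $\Gr=G(\CC((t)))/G(\CO)$ be the affine Grassmannian. The degree of $g\in\Gr$ is the element $a\in A$ with $\chi(a)=\on{ord}_t\chi(g)$ for all characters $\chi$. Put
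$$\Gr^+=\{g:\ gV_\CO\subset V_\CO\}.$$
Since $f$ embeds $W^*$ in $\CC[V]$, every $g\in\Gr^+$ also satisfies $gW_\CO\subset W_\CO$. If $G$ is a torus, then $\Gr^+$ consists of the points $t^a$ with $a$ in a semigroup $A_+\subset A$. For toric $X$ this is the semigroup of \cite{AK}.

Let $Z\subset\Gr^+$ be a finite union of closures of $G(\CO)$-orbits, all of degree $a$. The stack $[Z/G(\CO)]$ classifies pairs $(P,P')$ of $G$-bundles on the formal disc, where $P'$ is a modification of $P$ of type $Z$. It is proper over the stack of $P$ and over the stack of $P'$. The associated modules of sections satisfy $V_{P'}\subset V_P$ and $W_{P'}\subset W_P$.

Choose $r$ with $t^rV_P\subset V_{P'}$ and $t^rW_P\subset W_{P'}$. For $n\ge r$ define two zero loci over $[Z/G(\CO)]$:
\begin{align*}
T_n&=\{\gamma\in V_{P'}/t^nV_P:\ f(\gamma)=0\text{ in }W_{P'}/t^nW_P\},\\
T'_n&=\{\gamma\in V_{P'}/t^nV_{P'}:\ f(\gamma)=0\text{ in }W_{P'}/t^nW_{P'}\}.
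\end{align*}
As in \cite[\S2]{BFN}, we replace $G(\CO)$ by a large finite-dimensional quotient. Different choices differ by gerbes under unipotent groups. We identify their homology by Gysin maps and omit them from the notation.

The truncations $T_{n+r}\to T'_n\to T_n$ are quasi-smooth. Hence
$$\mathsf T(Z):=\varinjlim H_\bullet(T_n)=\varinjlim H_\bullet(T'_n).$$
There are proper maps $p:T_n\to J_n$ and $p':T'_n\to J_n$, which retain $(P,\gamma)$ and $(P',\gamma)$ respectively. Each of them forms Cartesian squares with the truncations from $n+1$ to $n$. So we get
$$p_*,\ p'_*:\ \mathsf T(Z)\longrightarrow R.$$
Comparing virtual dimensions gives $\deg p_*\zeta=\deg p'_*\zeta+2c_1(a)$.

Suppose that $Z=\{t^a\}$ for a central cocharacter $a$. Then $p'_*$ is an isomorphism, and we put $E_{a!}=p_*(p'_*)^{-1}$. This is the direct image under the self-embedding $E_a:\gamma\mapsto t^a\gamma$. It sends $F^kR$ to $F^{k+\theta(a)}R$, and $E_{a!}E_{b!}=E_{a+b\,!}$ by base change. When $G$ is a torus, these operators make $\sH^\bullet(\Lambda^0X)$ a $\CC[A_+]$-module.

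Let $\CI\subset R[A]:=R\otimes\CC[A]$ be the $\CC[A]$-submodule generated by the {\em Hecke relations}
$$p_*\zeta-q^a\,p'_*\zeta,\qquad\zeta\in\mathsf T(Z),$$
for all $Z$ as above. Let $\mathcal F^k\subset R[A]$ be the sum of the subspaces $q^bF^jR$ with $j\ge0$ and $j+\theta(b)\ge k$.

\begin{defn}
The Floer cohomology is $HF(\Lambda X)=\varprojlim_kR[A]/(\CI+\mathcal F^k)$.
\end{defn}

For a torus this is a completion of $\sH^\bullet(\Lambda^0X)\otimes_{\CC[A_+]}\CC[A]$. Note that its definition involves only jets, and no curves in $X$. We can now state our result.

\begin{thm}\label{main}
Let $X=Y/\!/G$ be as in \ref{setup}, and let $\tau$ be as in Proposition \ref{wall}.
\begin{itemize}
\item[(a)] The fusion product induces a product on $HF(\Lambda X)$, and there is a canonical isomorphism of graded $\CC[A]$-algebras
$$HF(\Lambda X)\simeq HQ_\tau(X).$$
For a Fano presentation the right-hand side is $HQ(X)$.
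\item[(b)] If $G$ is a torus and the presentation is Fano, no completion is needed. The fusion product descends to the localization, and
$$\sH^\bullet(\Lambda^0X)\otimes_{\CC[A_+]}\CC[A]\simeq HQ(X)$$
as graded $\CC[A]$-algebras.
\end{itemize}
\end{thm}

\section{Proof of Theorem \ref{main}.}

We first construct an algebra homomorphism $\Phi:R[A]\to HQ_\tau(X)$ which kills $\CI$. We then show that the Hecke relations account for its whole kernel.

\subsection{Inserting jets at light points.}
Let $\FM$ be the smooth stack of curves with $k$ markings and $l$ light points in which each component has at least two special points. Contracting the components with exactly two special points and no light point gives a flat morphism from $\FM$ to Hassett's space $\overline M_{k|l}$. The contraction of the curve is an isomorphism near the light points. We only need $\overline M_{2|1}$, which is a point, and $\overline M_{2|2}\simeq\overline M_{3|1}\simeq P^1$.

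Put $D=\sum n_jy_j$. The stacks $J_D$ form a family over $\overline M=\overline M_{k|l}$, and restriction of quasimaps to $D$ gives
$$\ev_D:\ Q_{k|l}(\beta)\longrightarrow\FM\times_{\overline M}J_D\longrightarrow J_D.$$

\begin{lem}
The morphism $\ev_D$ is quasi-smooth.
\end{lem}

\begin{proof}
The second arrow is a base change of a morphism of smooth stacks. The first has tangent complex $R\Gamma(C,u^*\mathbb T(-D))$, where $\mathbb T=[\mathfrak g\to V\to W]$ lies in degrees $-1,0,1$. The map $df:V\to W$ is surjective over $Y^s$. So $\mathcal H^1(u^*\mathbb T)$ has finite support, and the hypercohomology vanishes in degrees $\ge2$.
\end{proof}

For $D=0$ the tangent complex above is the obstruction theory of \cite{CKM}.

On $Q_{2|1}(\beta)$, the component containing $y_1$ has a canonical coordinate $w$. It takes the values $0$ and $\infty$ at the special points on the side of $x_1$ and $x_2$ respectively, and the value $1$ at $y_1$. The coordinate $t=w-1$ identifies $J_{ny_1}$ with $J_n$. Any other local coordinate gives the same identification on homology, because $\on{Aut}(\CO/t^n)$ is connected.

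For $\xi\in\sH^\bullet(J_n)$ define an $\CN$-linear operator $\Psi(\xi)$ on $H^\bullet(X)\otimes\CN$ by
$$(\Psi(\xi)\alpha_1,\alpha_2)=\sum_\beta q^\beta\int_{\ev_D^!\xi}\ev_1^*\alpha_1\,\ev_2^*\alpha_2 ,\qquad D=ny_1.$$
It has degree $\deg\xi$. Since Gysin maps compose, it depends only on the image of $\xi$ in $R$.

\begin{prop}\label{psi}
The operators $\Psi$ have the following properties.
\begin{itemize}
\item[(i)] $\Psi(\xi)\alpha\equiv\kappa(\xi)\cup\alpha$ modulo $\CN_{\ge1}$ for $\alpha\in H^\bullet(X)$. If $\xi\in F^kR$, the matrix entries of $\Psi(\xi)$ lie in $\CN_{\ge k}$.
\item[(ii)] $\Psi(\xi\cdot\eta)=\Psi(\xi)\Psi(\eta)$.
\item[(iii)] $\Psi(\xi)(\alpha_1\circ\alpha_2)=(\Psi(\xi)\alpha_1)\circ\alpha_2$.
\item[(iv)] $\Psi(p_*\zeta)=q^a\Psi(p'_*\zeta)$ for $\zeta\in\mathsf T(Z)$, where $Z$ has degree $a$.
\end{itemize}
\end{prop}

\begin{proof}
(i) We have $Q_{2|1}(0)=X$, and on it $\ev_D$ is the section of $J_n^{=0}\to X$ given by constant jets. This proves the first claim. For a quasimap of class $\beta$, some $\sigma_i$ restricts on the component of $y_1$ to a nonzero section of a line bundle of degree at most $\theta(\beta)$. So $\ev_D$ misses $J_n^{\ge k}$ if $\theta(\beta)<k$.

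For (ii) and (iii) we use two observations. Let $B\subset\overline M=P^1$ be an affine open set over which the light points are distinct. Choose local coordinates along them, so that $J_D=\prod J_{n_j}\times B$. Take classes $\xi_j$ on the $J_{n_j}$, apply $\ev_D^!$ to $(\boxtimes\,\xi_j)\boxtimes[B]$, and push forward to $X^k\times B$. We get a cohomology class whose restriction to $X^k\times\{b\}$ is independent of $b$. By base change, this restriction is given by the same construction on the fiber over $b$.

Secondly, suppose that $b$ represents a nodal curve. Then $\FM_b$ is a reduced normal crossing divisor in $\FM$. Its equation is the product of the smoothing parameters of the nodes lying over the node of $b$. So $[\FM_b]$ is the direct image of the fundamental class of the normalization, which classifies curves split at one such node. The pullback of $Q_{k|l}(\beta)$ to the normalization is
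$$\coprod_{\beta_1+\beta_2=\beta}Q_1(\beta_1)\times_XQ_2(\beta_2),$$
where $Q_1$ and $Q_2$ are the quasimap stacks of the two halves. By base change and composition of Gysin maps, the invariant at $b$ is obtained by contracting the invariants of the two halves with the class of the diagonal of $X$.

(ii) On $\overline M_{2|2}$ use the coordinate $s$ defined by $w(y_1)=1$, $w(y_2)=1+s$. For $s\ne-1,\infty$, the family $J_{my_1+ny_2}$ is the one defining the fusion product. Specialization commutes with $\ev_D^!$ and with the proper direct image to $X^2\times\mathbb A^1$ over this locus. The fiber of $Q_{2|2}(\beta)$ over $s=0$ is $Q_{2|1}(\beta)$. Hence $\Psi(\xi\cdot\eta)$ is the invariant with insertions $\xi,\eta$ at a general value of $s$. Now take $B=P^1-\{0,\infty\}$ and move to the nodal curve $s=-1$. There the invariant is $\Psi(\xi)\Psi(\eta)$.

(iii) In $\overline M_{3|1}$ compare the nodal curve on which $y_1$ lies with $x_1$ and the one on which it lies with $x_3$. The two invariants are $((\Psi(\xi)\alpha_1)\circ\alpha_2,\alpha_3)$ and $(\Psi(\xi)(\alpha_1\circ\alpha_2),\alpha_3)$.

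(iv) Let $Q'$ classify a quasimap $(C,P',\gamma)\in Q_{2|1}(\beta-a)$ together with a bundle $P$ of which $P'$ is a modification of type $Z$ at $y_1$. Here $\gamma$ is a section of $V_{P'}$ with $f(\gamma)=0$. Then $(C,P,\gamma)$ is a quasimap of class $\beta$. The modification does not affect stability, since it takes place on a component carrying a light point. By definition,
$$Q'=Q_{2|1}(\beta-a)\times_{J_{n-r}}T'_{n-r}.$$
On the other hand,
$$R\Gamma(C,V_{P'})=R\Gamma(C,V_P)\times_{V_P/t^nV_P}V_{P'}/t^nV_P,$$
and the same holds for $W$. Taking zero loci of $f$, we obtain
$$Q'=Q_{2|1}(\beta)\times_{J_n}T_n .$$
The projections of $Q'$ to $T_n$ and $T'_{n-r}$ are thus quasi-smooth, and they commute with the truncation $T_n\to T'_{n-r}$. So $\zeta$ has a well-defined Gysin pullback to $Q'$. By base change, its direct images on $Q_{2|1}(\beta)$ and $Q_{2|1}(\beta-a)$ are $\ev_D^!p_*\zeta$ and $\ev_D^!p'_*\zeta$. Both projections preserve $\ev_1$ and $\ev_2$, and (iv) follows.
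\end{proof}

Put $\Phi(\xi)=\Psi(\xi)1$ and extend $\Phi$ linearly over $\CC[A]$. In (iii) take $\alpha_1=1$ and $\alpha_2=\upsilon^{-1}*_\tau\alpha$. By Proposition \ref{wall} we get $\Psi(\xi)\alpha=\Phi(\xi)*_\tau\alpha$. So $\Phi$ is multiplicative by (ii). The element $\Phi(1)$ is an idempotent congruent to $1$, hence equals $1$. Thus
$$\Phi:\ R[A]\longrightarrow HQ_\tau(X)$$
is a homomorphism of graded algebras. It kills $\CI$ by (iv), and it sends $\mathcal F^k$ to $H^\bullet(X)\otimes\CN_{\ge k}$ by (i).

\subsection{Removing base points.}
Put $Y_n=\{\gamma\in V_\CO:f(\gamma)\in t^nW_\CO\}$. We call a finite union of closures of $G(\CO)$-orbits in $\Gr$ a {\em bounded set of level $k$} if $\on{ord}_t\theta(g)=k$ on it.

\begin{lem}\label{bounded}
Let $k\ge0$.
\begin{itemize}
\item[(i)] There is a bounded set $Z_k$ of level $k$ such that, for $n\gg0$, every $\gamma\in Y_n$ with $\ell(\gamma)=k$ lies in $gV_\CO$ for some $g\in Z_k$.
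\item[(ii)] Let $Z$ be any bounded set of level $k$. For $n\gg0$, such a $\gamma$ lies in $gV_\CO$ for at most one $g\in Z$.
\end{itemize}
\end{lem}

\begin{proof}
(i) First let $\gamma\in Y(\CO)$. Its generic point defines a $\CC((t))$-point of $X$. This extends to an $\CO$-point, which lifts to $\gamma_0\in Y^s(\CO)$. So $\gamma=g\gamma_0$ with $g\in G(\CC((t)))$ and $\on{ord}_t\theta(g)=k$.

Choose $i$ such that $\sigma_i(\gamma_0)$ is a unit, and let $U=\{\sigma_i\ne0\}\subset Y$. The action map $G\times U\to U\times U$ is a closed embedding of affine varieties. Hence the matrix entries of $g^{\pm1}$ are fixed polynomials in $\gamma$, $\gamma_0$, $\sigma_i(\gamma)^{-1}$ and $\sigma_i(\gamma_0)^{-1}$. Their poles are bounded in terms of $k$, and this gives $Z_k$.

Now choose $n'>k$ with $t^{n'}V_\CO\subset gV_\CO$ for all $g\in Z_k$. By Greenberg's theorem \cite{Gr}, for $n\gg0$ every element of $Y_n$ is congruent modulo $t^{n'}$ to a point of $Y(\CO)$. This proves (i).

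(ii) Let $r$ bound the poles of $g^{\pm1}$ on $V$ and $W$ for $g\in Z$. Suppose that $\gamma_j=g_j^{-1}\gamma\in V_\CO$ for $j=1,2$. Then $\ell(\gamma_j)=0$ and $\gamma_j\in Y_{n-r}$. By Hensel's lemma, $\gamma_1$ is congruent modulo $t^{n-r}$ to some $\gamma'\in Y^s(\CO)$. So $g_2^{-1}g_1\gamma'\equiv\gamma_2$ modulo $t^{n-3r}$, and therefore $g_2^{-1}g_1\gamma'\in Y^s(\CO)$. The action on $Y^s$ is proper, so $g_2^{-1}g_1\in G(\CO)$.
\end{proof}

\begin{prop}\label{generate}
For every $k\ge0$ we have
$$F^kR\ \subset\ \CI+\sum_{\theta(b)=k}q^bR+\mathcal F^{k+1}.$$
\end{prop}

\begin{proof}
Let $\xi\in F^kR$. Choose $m\ge 0$ so that $Z=t^{m\delta}Z_k$ lies in $\Gr^+$. It has level $k'=k+m\theta(\delta)$. Write $Z=\coprod Z^a$ according to degree, and let $T_n$, $T'_n$ be the disjoint unions of the corresponding stacks.

For $n\gg0$, the class $\xi'=E_{m\delta\,!}\,\xi$ is represented on $J_n^{\ge k'}$. We may take it to be supported on jets $t^{m\delta}\gamma$ with $\ell(\gamma)\ge k$ and $\gamma\in Y_{n-r}$, where $r$ does not depend on $n$.

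The proper map $p$ sends $T_n$ into $J_n^{\ge k'}$. The preimage of $J_n^{=k'}$ is the open part $T_n^\circ$ on which $\gamma$, viewed as a section of $V_{P'}$, has $\ell=0$. By Lemma \ref{bounded}(ii), $p$ maps $T_n^\circ$ homeomorphically onto a closed subset of $J_n^{=k'}$. By Lemma \ref{bounded}(i), this subset contains the part of the support of $\xi'$ in $J_n^{=k'}$. Hence
$$\xi'|_{J_n^{=k'}}=p_*\zeta^\circ\quad\text{for some }\zeta^\circ\in H_\bullet(T_n^\circ).$$

The preimage of $T_n^\circ$ in $T'_n$ is $(p')^{-1}(J_n^{=0})$. The $G(\CO)$-orbits in $Z$ cut it into finitely many strata, each an iterated affine bundle over a partial flag bundle over $X$. So its homology is pure. By Lemma \ref{pure}, the Gysin pullback of $\zeta^\circ$ extends to a class $\zeta=\sum\zeta^a$ on $T'_n$.

After increasing $n$, base change shows that $\xi'-p_*\zeta$ is a class on $J_n^{\ge k'}$ vanishing on $J_n^{=k'}$. So it lies in $F^{k'+1}R$. Modulo $\CI+\mathcal F^{k+1}$ we now have
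$$\xi\equiv q^{-m\delta}\xi'\equiv q^{-m\delta}\sum_ap_*\zeta^a\equiv\sum_aq^{a-m\delta}p'_*\zeta^a ,$$
and $\theta(a-m\delta)=k$.
\end{proof}

\noindent{\bf Remark:} The factor $t^{m\delta}$ is needed even for toric $X$. Present the Hirzebruch surface $F_1$ with the weights $(1,0),(1,0),(0,1),(1,1)$. The arc $(t,t,1,1)$ has its center in $\mathcal D$, but it is not in the image of any $E_a$ with $0\ne a\in A_+$. The stratification used in \cite[\S5]{AK} has to be corrected accordingly.

\subsection{End of the proof of (a).}
Choose a graded section $\iota:H^\bullet(X)\to R$ of $\kappa$, so that $R=\iota H^\bullet(X)+F^1R$. Let $\CC[A]_k$ be the span of the $q^b$ with $\theta(b)=k$. Consider the maps
$$H^\bullet(X)\otimes\CC[A]_k\overset{\iota}\longrightarrow\frac{\CI+\mathcal F^k}{\CI+\mathcal F^{k+1}}\overset{\Phi}\longrightarrow H^\bullet(X)\otimes\CC[A]_k .$$
The first is surjective by Proposition \ref{generate}. The composite is the identity by Proposition \ref{psi}(i). So both are bijective, for every $k\in\BZ$.

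The filtrations on $R[A]$ and $\CN$ are exhaustive. Therefore $\Phi$ induces isomorphisms
\begin{equation}\label{level}
R[A]/(\CI+\mathcal F^k)\simeq H^\bullet(X)\otimes\CN/\CN_{\ge k},
\end{equation}
and in the limit an isomorphism $HF(\Lambda X)\simeq HQ_\tau(X)$. Since $\Phi$ is multiplicative and $R[A]$ has dense image, the fusion product extends uniquely to a continuous product on $HF(\Lambda X)$. It corresponds to $*_\tau$. This proves (a).

\begin{lem}\label{degree}
Let $G$ be a torus and $\theta=\rho c_1$. If $j\ge0$ and $2j>\rho d$, the degree $d$ part of $F^jR$ lies in $F^\infty R$.
\end{lem}

\begin{proof}
Let $n\gg0$. By Lemma \ref{bounded}(i), every $\gamma\in Y_n$ with $\ell(\gamma)=j$ lies in $t^aV_\CO$ for one of finitely many $a$ with $c_1(a)=j/\rho$. The center of $t^{-a}\gamma$ lies in $Y^s$, so $f:t^aV_\CO\to t^aW_\CO$ is a submersion at $\gamma$.

Count dimensions modulo $t^MV_\CO$ with $M\gg n$. The lattice $t^aV_\CO$ has dimension $M\dim V-(\det V)(a)$. The condition $f(\gamma)\in t^nW_\CO$ imposes $n\dim W-(\det W)(a)$ independent equations. It follows that the locus $\ell=j$ in $J_nY$ has dimension at most $n\dim Y-j/\rho$.

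Its equivariant homology therefore vanishes in degree $2n\dim Y-d$. So $F^jR$ and $F^{j+1}R$ agree in degree $d$, and we can iterate.
\end{proof}

\subsection{End of the proof of (b).}
For a torus we have
$$\sH^\bullet(\Lambda^0X)\otimes_{\CC[A_+]}\CC[A]=R[A]/\bigl(\CI+(F^\infty R)[A]\bigr).$$
Fix a degree $d$ and an integer $k$ with $2k>\rho d$. In degree $d$, the space $\mathcal F^k$ is spanned by elements $q^b\xi$ with $\xi\in F^jR$, $\deg\xi=d-2c_1(b)$ and $j+\rho c_1(b)\ge k$. These satisfy $2j>\rho\deg\xi$. By Lemma \ref{degree}, $\mathcal F^k$ coincides with $(F^\infty R)[A]$ in degree $d$. Also $H^\bullet(X)\otimes\CN_{\ge k}$ vanishes in degree $d$.

So \eqref{level} gives the isomorphism in (b). In particular $\CI+(F^\infty R)[A]=\ker\Phi$ is an ideal, and the fusion product descends. This completes the proof of Theorem \ref{main}.\qed

\section{Concluding remarks}

\subsection{Hypersurfaces.}\label{example}
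Let $G=\CC^*$, and let $Y\subset\CC^N$ be the cone over a smooth hypersurface of degree $d<N$. Let $h\in R$ be the equivariant parameter and $o\in\sH^\bullet(J_1)$ the class of the vertex. Intersecting $Y$ with a general line through the vertex gives $h^{N-1}=d\cdot o$.

The linear space $\{\gamma(0)=0\}$ lies in $J_dY$, and its class is $E_{1!}1$. The $d-1$ equations added between $J_1Y$ and $J_dY$ have weight $d$ and vanish identically on this space. Hence $o=(dh)^{d-1}E_{1!}1$ in $R$, and the localization satisfies
$$h^{N-1}=d^d\,q\,h^{d-1}.$$
For $d\le N-2$, the class $\Phi(h)$ is the hyperplane class for reasons of degree. We recover Beauville's relation \cite{Bea}.

\subsection{More general varieties.}\label{general}
The fusion product and the filtration make sense for the cone $Y$ over any smooth $X\subset P^{N-1}$. The Gysin maps do not. For a complete intersection, however, they coincide with fusion with the fundamental class $[Y]\in H_\bullet^{\CC^*}(J_1Y)$, which is the image of the unit. So for any cone we can define $R$ as the limit of the groups $H^{\CC^*}_{2n\dim Y-\bullet}(J_nY)$ under fusion with $[Y]$. We put $\sH^\bullet(\Lambda^0X)=R/F^\infty R$ as before, with $\ell(\gamma)=\on{ord}_t\gamma$.

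\begin{prop}
Suppose that $X$ has codimension $c$, and that the ideal of $Y$ is generated by forms of degree $e$, with $ec\ge N$. Then $h^{\dim X+1}=0$ in $\sH^\bullet(\Lambda^0X)$.
\end{prop}

\begin{proof}
Fix $k$ and let $n>ek$. A point of $J_nY$ of order $j\le k$ has the form $t^j\gamma'$. Here $\gamma'$ is defined modulo $t^{n-j}$, and the only condition is that it reduce to a point of $J_{n-ej}(Y-0)$. So this stratum is an iterated affine bundle over $Y-0$, of dimension
$$(n-ej)\dim Y+N(e-1)j=n\dim Y+j(ec-N)\ \ge\ n\dim Y.$$
Its equivariant homology vanishes in degrees below $2n\dim Y-2\dim X$. Thus every element of $R$ of degree greater than $2\dim X$ lies in $F^{k+1}R$, for all $k$.
\end{proof}

This applies to the Pl\"ucker cone of the Grassmannian $X=G(2,8)$, which is the spectrum of its Cox ring. Here $N=28$, $c=15$ and $e=2$, so $h^{13}=0$. On the other hand, the thirteenth quantum power of the hyperplane class is nonzero by the quantum Pieri rule \cite{Ber}. So no ring homomorphism $\sH^\bullet(\Lambda^0X)\to HQ(X)$ sends $h$ to the hyperplane class. The complete intersection hypothesis in Theorem \ref{main}(b) therefore cannot be dropped.

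The same Grassmannian is covered by Theorem \ref{main}(a), through its presentation with $G=GL_2$. It remains open whether every Fano manifold has some arc model which computes its quantum cohomology.

\end{document}
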